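# The $\Phi^4_3$ limit of the dilute Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the complex $\Phi^4_3$ measure on the torus from the grand-canonical Gibbs state of a dilute three-dimensional Bose gas. The pair potential is fixed, nonnegative, radial and of finite range, and hard spheres are allowed. Throughout the critical window, all rescaled reduced density matrices converge in Hilbert–Schmidt norm to the correlations of the field theory with coupling $8\pi a$, where $a$ is the scattering length. We also identify the first correction to the density and the dependence of the free energy on the mass. For interaction ranges $\varepsilon=\lambda^\eta$, a fixed potential corresponds to $\eta=1$, and the result covers all dilute exponents $1/2<\eta\le1$. The previous derivations, by Nam, Zhu and Zhu and by Liang, reach $\eta<1/26$. The proof combines a convergent expansion for the law of a filtered Husimi field with a universality theorem for classical measures.

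## 1. Introduction

The complex $\Phi^4_3$ theory on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ is the formal probability measure
$$
d\nu_{g,m}(\varphi)\propto\exp\Big[-\int_{\mathbb T^3}\Big(|\nabla\varphi|^2+(1+m)|\varphi|^2+\frac g2|\varphi|^4\Big)\Big]\,\mathrm D\varphi .
$$
Its construction requires Wick ordering and a logarithmically divergent mass counterterm [GJ73, Fel74, BG20]. In physics it is the accepted description of a dilute Bose gas near condensation, with $g=8\pi a$. This description underlies the predicted shift of the critical temperature [BBHLV99, AMT01] and its finite-size scaling [MBH01].

We derive this measure from the bosonic Hamiltonian
$$
\mathbb H_{\lambda,\vartheta}=\bigoplus_{n\ge0}\Big(\lambda\sum_{j=1}^n(-\Delta_{x_j}-\vartheta)+\lambda^2\sum_{i<j}w_\varepsilon(x_i-x_j)\Big),\qquad\lambda\to0, \tag{1.1}
$$
where $w_\varepsilon$ is the periodization of $\varepsilon^{-3}v(\cdot/\varepsilon)$. The interparticle distance is of order $\lambda^{1/2}$, so the gas is dilute when $\varepsilon\ll\lambda^{1/2}$. The case $\varepsilon=\lambda$ is the physical one. After a dilation, it is the gas with the fixed potential $v$ at inverse temperature $1/\lambda$.

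The derivation of nonlinear Gibbs measures from quantum gases was initiated in [LNR15]. Interactions of fixed range in dimensions two and three were treated in [LNR21, FKSS22], and the local $\Phi^4_2$ theory in [FKSS23]. Nam, R. Zhu and X. Zhu [NZZ25] obtained $\Phi^4_3$ for $\varepsilon\ge\lambda^\eta$ with small $\eta$. Liang [Lia26], whose paper is our starting point, proved Hilbert–Schmidt convergence for $\eta<1/2$ in two dimensions and $\eta<1/26$ in three. In all these results each particle interacts with many others at once. Jougla and Rougerie [JR26] single out the dilute regime as an open problem.

For $\varepsilon=\lambda$, and also for $\lambda\ll\varepsilon\ll\lambda^{1/2}$, we find $\vartheta_\lambda$ such that the Gibbs state at $\vartheta=\vartheta_\lambda-m$ satisfies
$$
\boxed{\ \big\|k!\lambda^k\Gamma^{(k)}_{\lambda,\vartheta}-\gamma^{(k)}_{\nu_{g,m}}\big\|_{\mathfrak S^2}\longrightarrow0\qquad\text{for all }k\ge1,\ m\in\mathbb R.\ }
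$$
The coupling $g$ need not be small, and $v$ need not be positive definite.

The earlier derivations compare the gas with the Hartree measure that has the same potential. At $\varepsilon=\lambda$ that measure has coupling $\int v$ instead of $8\pi a$, and for hard spheres it does not exist. We work instead with the exact law of a filtered Husimi field, that is, of a smoothed lower symbol. The filter introduces noninteracting particles of negative fugacity. An inequality for independent sets of graphs (Lemma 4.2) shows that their effect survives arbitrarily strong repulsion. This makes a cluster expansion converge at the critical point. What remains is a classical measure with a real quasi-local action, which we compare directly with the usual regularization of $\Phi^4_3$.

Several tools come from elsewhere. Lower symbols are central in [LNR15, LNR21], and the Gaussian representation of free states in [Lia26]. The loop representation goes back to Ginibre [Gin71], and small-field effective actions for lattice bosons were constructed in [BFKT10]. Our use of repulsion is related to [SU09]. On the classical side we use Polchinski's equation [Pol84, BBD24]. Combining a truncated flow with a stochastic equation follows [Duc21, GM24], and finite-order perturbation theory on small fields goes back to [BCG+80]. Maximum principles for $\Phi^4_3$ appear in [MW20]. Weak universality for the dynamical model is proved in [HX18, EX20].

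Our results concern a box whose side is of the order of the length at which critical fluctuations become nonlinear. They do not determine the critical temperature in infinite volume, for which see the bounds in [SU09, NNSS26]. We also do not treat the non-dilute exponents $1/26\le\eta\le1/2$.

### 1.1. Organization of the paper

Section 2 states the main theorem and a comparison theorem for classical measures. Section 3 introduces the filtered field. We compute its action in Section 4 and bound its size in Section 5. Sections 6 and 7 prove the comparison theorem, and Section 8 concludes. Appendix A treats two-body scattering.

## 2. Setup and results

### 2.1. Classical field theory

Let $h=1-\Delta$ on $L^2(\mathbb T^3)$. For $t>0$, let $\mu_t$ be the centered circular complex Gaussian measure with covariance $C_t=e^{-th}h^{-1}$. For a measure $\nu$ on fields, write $\gamma^{(k)}_\nu=\int|\varphi^{\otimes k}\rangle\langle\varphi^{\otimes k}|\,d\nu$. For $g>0$ and $m\in\mathbb R$, set
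$$
d\nu^\tau_{g,m}=\frac1{z^\tau_{g,m}}\exp\Big[-\frac g2\int:\!|\varphi|^4\!:-\Big(m+2g^2\int C_\tau(x)^3dx\Big)\int:\!|\varphi|^2\!:\Big]d\mu_\tau ,
$$
with Wick ordering relative to $\mu_\tau$.

**Proposition 2.1.** *As $\tau\to0$, the measures $\nu^\tau_{g,m}$ converge weakly on $H^{-1}(\mathbb T^3)$ to a measure $\nu_{g,m}$. Their correlation operators converge in $\mathfrak S^2$ to those of $\nu_{g,m}$, and the expectation of $\int:\!|\varphi|^2\!:$ converges to a number $\mathcal M(g,m)$. The convergence is locally uniform in $(g,m)$, so the limits are continuous.*

This is the usual definition of the $\Phi^4_3$ measure by removal of a cutoff. Section 8 contains a proof in the form stated.

### 2.2. Many-body framework

The operator (1.1) acts on the bosonic Fock space over $L^2(\mathbb T^3)$. Unbounded potentials, including hard cores, are defined through the increasing limit of their truncations. We put
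$$
Z_{\lambda,\vartheta}=\operatorname{Tr}e^{-\mathbb H_{\lambda,\vartheta}},\qquad
\Gamma_{\lambda,\vartheta}=Z_{\lambda,\vartheta}^{-1}e^{-\mathbb H_{\lambda,\vartheta}},\qquad
\Gamma^{(k)}=\sum_{n\ge k}\binom nk\operatorname{Tr}_{k+1,\dots,n}\Gamma_n .
$$
The number operator is $\mathcal N$. The *free gas* has $v=0$ and $\vartheta=-1$. Its partition function is $Z_{\rm free}$ and its mean particle number is $N_{\rm free}=\operatorname{Tr}(e^{\lambda h}-1)^{-1}$. Finally, $\rho_c=\sum_{j\ge1}(4\pi j)^{-3/2}$.

### 2.3. The dilute model

**Assumption 2.2.** The function $v:\mathbb R^3\to[0,\infty]$ is measurable, radial, compactly supported and not almost everywhere zero. One of the following holds.

- **(a)** $\varepsilon=\lambda$. We set $g=8\pi a$, where $a$ is the scattering length of $-2\Delta+v$.
- **(b)** $v$ is bounded and $\lambda\ll\varepsilon\ll\lambda^{1/2}$. We set $g=\int v$.

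**Theorem 2.3 (Derivation of $\Phi^4_3$).** *Under Assumption 2.2 there are numbers $\vartheta_\lambda=2g\rho_c\lambda^{-1/2}(1+o(1))$ with the following properties. Let $m\in\mathbb R$ and $\vartheta=\vartheta_\lambda-m$. Then $Z_{\lambda,\vartheta}<\infty$ for small $\lambda$. As $\lambda\to0$, locally uniformly in $m$,*
$$
\big\|k!\lambda^k\Gamma^{(k)}_{\lambda,\vartheta}-\gamma^{(k)}_{\nu_{g,m}}\big\|_{\mathfrak S^2}\to0\qquad\text{for every }k\ge1, \tag{2.1}
$$
$$
\lambda\big(\operatorname{Tr}(\mathcal N\Gamma_{\lambda,\vartheta})-N_{\rm free}\big)\to\mathcal M(g,m), \tag{2.2}
$$
$$
\log\frac{Z_{\lambda,\vartheta}}{Z_{\lambda,\vartheta_\lambda}}+m\lambda N_{\rm free}\to\lim_{\tau\to0}\log\frac{z^\tau_{g,m}}{z^\tau_{g,0}} . \tag{2.3}
$$

The number $\vartheta_\lambda$ is fixed by a renormalization condition in Section 8, and we evaluate only its leading term. The position of the critical window is given precisely in terms of the density by (2.2).

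**Corollary 2.4 (Fixed potential).** *Let $v$ be as in case (a), for example the hard-sphere potential of diameter $a$. Consider $\sum_j-\Delta_j+\sum_{i<j}v(x_i-x_j)$ on the torus of side $2\pi\beta$, at inverse temperature $\beta\to\infty$ and chemical potential $\beta^{-2}(\vartheta_{1/\beta}-m)$. After unitary dilation to $\mathbb T^3$, $k!\beta^{-k}\Gamma^{(k)}\to\gamma^{(k)}_{\nu_{8\pi a,m}}$ in $\mathfrak S^2$. The density is*
$$
\rho=\rho_c\beta^{-3/2}+\Big(c_0+\frac{\mathcal M(8\pi a,m)}{(2\pi)^3}+o(1)\Big)\beta^{-2},\qquad
c_0=-\frac1{4\pi}+\sum_{x\in2\pi\mathbb Z^3\setminus\{0\}}\frac{e^{-|x|}}{4\pi|x|}.
$$

The relative correction to the ideal critical density is thus of order $\rho^{1/3}$. It depends on $v$ only through $a$, and it is given by the renormalized expectation of $|\varphi|^2$. This is the finite-volume form of the relation used in [BBHLV99].

### 2.4. A quantitative comparison

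All objects below depend on a small cutoff $\tau$. For the Bose gas, $\tau=\lambda/2$. We write $X\prec Y$ if $\|X\|_{L^q}\le C_{q,\delta}\tau^{-\delta}Y$ for all $q<\infty$ and $\delta>0$, uniformly in scale parameters. Here $X$ may be random or deterministic. A quantity is *negligible* if it is smaller than every power of $\tau$. An event is *overwhelming* if its complement has negligible probability. At scale $t$ we use the norm
$$
\|\varphi\|_t=\max_{0\le j\le2}t^{1/4+j/2}\|\partial^j\varphi\|_\infty ,
$$
where $\partial^j$ runs over the spatial derivatives of order $j$.

A *vertex of degree $n$* is a real functional
$$
V(\varphi)=\int\overline{\varphi(x_1)\cdots\varphi(x_n)}\,\varphi(y_1)\cdots\varphi(y_n)\,d\mathsf k ,
$$
where $\mathsf k$ is a finite complex measure invariant under translations and under $x\mapsto-x$. It has *size $Y$* if
$$
\int(1+\operatorname{diam}/\sqrt\tau)^j\,d|\mathsf k|\le C_{n,j}Y\qquad\text{for all }j,
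$$
where diam is the diameter of the $2n$ points. We identify a vertex of degree one with a real even Fourier multiplier. For $V$ of degree two, $\Sigma_t[V]$ denotes the degree-one part of $\int V(\cdot+\xi)\,d\mu_t(\xi)$.

**Definition 2.5.** A family of probability measures $\nu=\varrho\,\mu_\tau$ is *admissible* if the following hold.

- **(A1)** On $\{\|\varphi\|_\tau\le3\tau^{-1/5}\}$ one has $\varrho=\mathcal Z^{-1}\exp(-\sum_{n\ge1}W_n)$, with $W_n$ a vertex of degree $n$. The vertex $W_1$ has size $\tau^{-1/2}$. For $n\ge2$, $W_n$ has size $\tau^{n-2}$ and total variation at most $C^n\tau^{n-2}$.
- **(A2)** The *coupling* $g=2(2\pi)^{-3}W_2(1)$ stays in a compact subset of $(0,\infty)$. Writing $W_1+\Sigma_\tau[W_2]=b+Q$ with $b\in\mathbb R$ and $\widehat Q(0)=0$, one has $b\prec1$.
- **(A3)** Under $\nu$, $\|\varphi\|_\tau\prec\tau^{-3/16}$.

We group the vertices by order:
$$
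W^{(1)}=W_1-b+W_2,\qquad W^{(2)}=b+W_3,\qquad W^{(r)}=W_{r+1}\quad(r\ge3).
$$
Here $b$ stands for the vertex $b\|\varphi\|_{L^2}^2$. The *renormalized mass* $\mathfrak m$ is the value at zero momentum of the degree-one part of
$$
\mathbb E\,W^{(2)}(\varphi+\xi)-\tfrac12\operatorname{Var}W^{(1)}(\varphi+\xi),\qquad\xi\sim\mu_\tau. \tag{2.4}
$$
For a Fourier multiplier $M$ with $0\le M\le C$ and $|M-1|\le C\tau h$, put
$$
\mathcal M_M(\nu)=\int\langle\varphi,M\varphi\rangle\,d\nu-\operatorname{Tr}(MC_\tau)+\operatorname{Tr}(MQC_\tau^2).
$$

**Theorem 2.6 (Comparison).** *Let $\nu,\nu'$ be admissible, with cutoffs $\tau$ and $\tau'\in[\tau/2,\tau]$, and with the same coupling and renormalized mass. Let $M,M'$ be multipliers as above. Then, for every $k$,*
$$
d_{\rm BL}(\nu,\nu')+\|\gamma^{(k)}_\nu-\gamma^{(k)}_{\nu'}\|_{\mathfrak S^2}+|\mathcal M_M(\nu)-\mathcal M_{M'}(\nu')|\le C_k\tau^{1/100},
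$$
*where $d_{\rm BL}$ is the bounded Lipschitz distance on $H^{-1}$.*

## 3. Proof strategy

We measure lengths in thermal units. Set $L=\lambda^{-1/2}$, $\Lambda=L\mathbb T^3$ and $R=L\varepsilon$, so that $L^{-1}\le R\to0$. Put
$$
v_L=L^{-1}R^{-3}v(\cdot/R),\qquad\mathsf h=L^{-2}-\Delta,\qquad p=e^{-\mathsf h},\qquad\alpha=\lambda(\vartheta+1),\qquad z=e^\alpha .
$$
Then (1.1) becomes $\bigoplus_n(H_n-\alpha n)$ on $\Lambda$, with $H_n=\sum_j\mathsf h_j+\sum_{i<j}v_L(x_i-x_j)$. We abbreviate $Z=Z_{\lambda,\vartheta}$ and $\gamma^{(k)}=k!\Gamma^{(k)}_{\lambda,\vartheta}$.

Let $\zeta,\zeta'$ be independent complex white noises on $\Lambda$, and let
$$
F(\Phi)=\sum_{n\ge0}\frac{z^n}{n!}\langle\Phi^{\otimes n},e^{-H_n}\Phi^{\otimes n}\rangle .
$$
The operator $e^{-H_n}$ is positive and trace class. Diagonalizing it defines each term of $F(\zeta)$ as a nonnegative random variable, and Wick's theorem gives $\mathbb EF(\zeta)=Z$. When $Z<\infty$, the *Husimi field* $\Phi$ is the field with density $F/Z$ relative to white noise. Its moments are the anti-normally ordered moments of the Gibbs state.

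Fix $\theta=1/4$ and define the filtered field
$$
u=\theta p\,\Phi+(\theta p)^{1/2}\zeta' .
$$
Complete the square in each Fourier mode. Relative to the Gaussian measure with covariance $\theta p(1-\theta p)^{-1}$, the law of $u$ then has density $Z^{-1}\det(1-\theta p)^{-1}B(u)$, where
$$
B(u)=\mathbb E\big[e^{-\theta\langle u+\zeta,\,p(u+\zeta)\rangle}F(u+\zeta)\big]. \tag{3.1}
$$

Let $K_\alpha=(1-(z-\theta)p)^{-1}$ and $K=K_0$. If $v=0$, then $B(u)=\det K_\alpha\,e^{\langle u,(K_\alpha-1)u\rangle}$. If also $\alpha<L^{-2}$, then $\Phi$ has covariance $(1-zp)^{-1}$, and given $u$ it is Gaussian with mean $K_\alpha u$ and covariance $K_\alpha$. We write $B_{\rm free}$ and $\mathbb E_0$ for the free gas. In general,
$$
\frac{d\,\mathrm{Law}(u)}{d\,\mathrm{Law}_0(u)}=\frac{Z_{\rm free}}Ze^{-W(u)},\qquad W=-\log\frac B{B_{\rm free}},\qquad\frac Z{Z_{\rm free}}=\mathbb E_0e^{-W}. \tag{3.2}
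$$

In the free gas $u$ has covariance $\theta pK^{-1}(1-p)^{-1}$. We normalize it by setting
$$
S=\big(\theta pK^{-1}(1-p)^{-1}\mathsf he^{\mathsf h/2}\big)^{1/2},\qquad\psi=S^{-1}u,\qquad\varphi(x)=L^{1/2}\psi(Lx).
$$
The free law of $\varphi$ is then exactly $\mu_\tau$, with $\tau=\lambda/2$. Let $\mathsf A=\theta pS^{-1}$ and $\mathsf D=\mathsf A^2(1+(\theta p)^{-1})$. Normal ordering gives, on symmetric tensors,
$$
\mathbb E|\psi^{\otimes k}\rangle\langle\psi^{\otimes k}|=\sum_{j=0}^k\binom kj^2j!\,\big(\mathsf A^{\otimes(k-j)}\gamma^{(k-j)}\mathsf A^{\otimes(k-j)}\big)\otimes\mathsf D^{\otimes j}. \tag{3.3}
$$
The operators $S,\mathsf A,\mathsf D$ are smooth functions of $\mathsf h\in[0,\infty)$ that decay exponentially with all derivatives. Their kernels are therefore smooth and rapidly decaying, uniformly in $L$. At $\mathsf h=0$ we have $S=\theta$ and $KS=\mathsf A=1$.

**Step 1: The action.** We expand $W$ for $\|u\|_\infty^2\le cL$. This gives (A1) and identifies the coupling.

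**Step 2: An a priori bound.** Repulsion gives $\|\psi\|_{C^2}\prec L^{3/8}$. This is (A3), and it places the field inside the domain of the expansion.

**Step 3: Universality.** We follow an admissible measure from scale $\tau$ to scale $\tau^{1/10}$. The effective coupling is a positive power of $\tau$ on this range, so a finite order of perturbation theory suffices for small fields. A maximum principle keeps the field small at each scale. At the last scale, the two measures of Theorem 2.6 have almost the same density.

**Step 4: Return to the gas.** We tune $\alpha$ and remove the filter in (3.3).

## 4. The effective action

A vertex on $\Lambda$ has *thermal size $Y$* if $\int(1+\operatorname{diam})^jd|\mathsf k|\le C_{n,j}Y|\Lambda|$ for all $j$. A constant has thermal size $Y$ if it is $O(Y|\Lambda|)$. Let
$$
U(\Phi)=\tfrac12\langle\Phi^{\otimes2},(p\otimes p-e^{-H_2})\Phi^{\otimes2}\rangle .
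$$

**Proposition 4.1.** *For large $L$, $|\alpha|\le1/20$ and $\|u\|_\infty^2\le cL$, we have $W=\sum_{n\ge0}W_n$, with $W_n$ a vertex of degree $n$. For $n\ge2$, $W_n$ has thermal size $L^{1-n}$ and total variation at most $C^nL^{1-n}|\Lambda|$. Moreover,*
$$
W_0+W_1+W_2=W^{\rm id}_\alpha+W^{\rm pair}_\alpha+W^{\rm rem}_\alpha,
$$
$$
W^{\rm id}_\alpha=-\log\det(K_\alpha K^{-1})-\langle u,(K_\alpha-K)u\rangle,\qquad
W^{\rm pair}_\alpha=z^2\,\mathbb E\,U(K_\alpha u+K_\alpha^{1/2}\zeta).
$$
*The three terms have thermal sizes $|\alpha|$, $L^{-1}$ and $\prec L^{-2}$. Their derivatives in $\alpha$, and those of $W_n$ for $n\ge2$, obey the same bounds, except that the derivatives of $W^{\rm id}_\alpha$ have thermal size $1$.*

We begin with the combinatorial estimate. For a graph $G$ with $|G|$ nodes, let
$$
A(G)=\sum_{I\text{ independent in }G}z^{|I|}(-\theta)^{|G|-|I|}.
$$
This quantity factorizes over connected components. Put $\kappa=7/8$.

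**Lemma 4.2.** *If $z\in\mathbb C$ and $|z-\theta|\le\kappa$, then $|A(G)|\le\kappa^{|G|}$ for every finite graph.*

*Proof.* Take a node with $d$ neighbours. Let $G'$ be the graph without this node, and $G''$ the graph without it and its neighbours. Then
$$
A(G)=-\theta A(G')+z(-\theta)^dA(G'').
$$
If $d=0$, this equals $(z-\theta)A(G')$. If $d\ge1$, induction and $|z|\le9/8$ give
$$
|A(G)|\le\kappa^{|G|}\big(\theta/\kappa+|z|\theta/\kappa^2\big)\le\tfrac{32}{49}\kappa^{|G|}.\qquad\square
$$

A *leg* is a path of duration one. A *strand* $\sigma$ is an open or closed path of integer duration $|\sigma|$, regarded as a chain of $|\sigma|$ legs. Let $\mathbb W^i_{xy}$ be the Brownian bridge measure of duration $i$ and mass $p^i(x,y)$. Define the measure on strands
$$
\mathfrak n_u=\sum_{i\ge1}\Big(\frac1i\int\mathbb W^i_{xx}\,dx+\iint\overline{u(x)}u(y)\,\mathbb W^i_{xy}\,dx\,dy\Big).
$$
Given finitely many strands, form a random graph $G$ on their legs. Each pair $e=\{\omega,\omega'\}$ is an edge, independently, with probability
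$$
f_e=1-\exp\Big(-\int_0^1v_L(\omega(t)-\omega'(t))\,dt\Big).
$$
Set $\mathcal A(\sigma_1,\dots,\sigma_j)=\mathbb EA(G)$.

**Lemma 4.3.** *For bounded $u$ and $0<z<9/8$,*
$$
B(u)=\sum_{j\ge0}\frac1{j!}\int\mathcal A\,d\mathfrak n_u^{\otimes j}. \tag{4.1}
$$

*Proof.* First let $z+\theta<1$. Expand both factors in (3.1) and use the Feynman–Kac formula. The term of degree $n$ is $1/n!$ times an integral over $n$ legs with weight
$$
\sum_{I\subset\{1,\dots,n\}}z^{|I|}(-\theta)^{n-|I|}\prod_{e\subset I}(1-f_e)=\mathbb EA(G).
$$
The Wick contractions of $\zeta$ glue the legs into strands, which gives (4.1). All series converge absolutely, by comparison with $\mathbb E\exp[(z+\theta)\langle|u|+\zeta,p(|u|+\zeta)\rangle]$.

By Lemma 4.2, the right side of (4.1) is analytic for $|z-\theta|<\kappa$. The left side is a power series in $z$ with nonnegative coefficients. By Pringsheim's theorem, such a series is singular at the positive point of its circle of convergence. Its radius is therefore at least $9/8$, and the identity extends. $\square$

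Let $N(\sigma)$ be the least number of time intervals into which $\sigma$ can be cut so that its lift to $\mathbb R^3$ has diameter at most $1/L$ on each. Put
$$
\ell(\sigma)=|\sigma|+\operatorname{diam}\sigma+L^{-2}N(\sigma).
$$
Let $f(\sigma,\sigma')$ be the probability of at least one edge between two strands.

**Lemma 4.4.** *There is $c_1>0$ such that*
$$
\int\kappa^{|\sigma|}e^{2c_1\ell(\sigma)}d\mathfrak n_1\le C|\Lambda|,\qquad
\int_\Lambda f(\sigma,\sigma'+x)\,dx\le\frac CL\,\ell(\sigma)\ell(\sigma').
$$

*Proof.* The successive exit times of Brownian motion from balls of radius $1/(2L)$ are independent copies of $L^{-2}\mathsf T$, for a fixed positive variable $\mathsf T$. For one free leg this gives $\mathbb P(N>n)\le e^{L^2}(\mathbb Ee^{-\mathsf T})^n$, hence $\mathbb Ee^\ell\le C$. Subadditivity, independence and Jensen's inequality give $\mathbb Ee^{c\ell}\le C^{ci}$ for $i$ legs and $c\le1$. For a closed strand, apply Cauchy–Schwarz to its two halves. The law of each half is bounded by a constant times Wiener measure. The first bound follows for small $c_1$.

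In case (b), the second bound follows from $1-e^{-y}\le y$ and $\int v_L=g/L$. In case (a), $v_L$ has range $C/L$. The range of $\omega-\omega'$ is covered by $N(\omega)+N(\omega')$ balls of radius $2/L$. So the translations for which the two legs interact have volume at most $CL^{-3}(N(\omega)+N(\omega'))$. Sum over pairs of legs. $\square$

*Proof of Proposition 4.1.* We allow complex $|\alpha|\le1/10$, so that $|z-\theta|<\kappa$. Cauchy's estimates then give the statements about derivatives.

**Step 1: Convergence.** Define the connected functions $\mathcal A^c$ by writing $\mathcal A$ as the sum, over partitions of the strands, of products of $\mathcal A^c$. Decompose the strands according to which of them are connected through $G$. This gives
$$
\mathcal A=\sum_{\text{partitions}}\ \prod_Pw(P)\prod_{\{P,P'\}}(1-f(P,P')),\qquad w(P)=\mathbb E[A(G_P);\ P\text{ connected}],
$$
where $f(P,P')$ is the probability of an edge between two blocks. By Lemma 4.2 and a union bound, $|w(P)|$ is at most $\prod_{\sigma\in P}\kappa^{|\sigma|}$ times the sum of $\prod f$ over trees on $P$.

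Now expand the last product in graphs on the blocks. Penrose's inequality [Pen67] states that, for $0\le f\le1$,
$$
\Big|\sum_{\text{connected graphs}}\prod(-f)\Big|\le\sum_{\text{trees}}\prod f .
$$
Also $f(P,P')\le\sum_{\sigma\in P,\sigma'\in P'}f(\sigma,\sigma')$. The trees inside the blocks and the tree between them form one spanning tree with two kinds of edges. Hence
$$
|\mathcal A^c(\sigma_1,\dots,\sigma_j)|\le2^{j-1}\prod_i\kappa^{|\sigma_i|}\sum_{\text{trees}}\ \prod_{\{i,i'\}}f(\sigma_i,\sigma_{i'}).
$$

Integrate the leaves one at a time with Lemma 4.4. A node of degree $d_i$ contributes at most $C^{d_i}d_i!$, and Cayley's formula gives $\sum_{\text{trees}}\prod d_i!\le C^jj!$. Thus
$$
\frac1{j!}\int|\mathcal A^c|\,e^{c_1\sum_i\ell(\sigma_i)}\,d\mathfrak n_1^{\otimes j}\le C^jL^{1-j}|\Lambda|. \tag{4.2}
$$
It follows that $\log B=\sum_{j\ge1}\frac1{j!}\int\mathcal A^c\,d\mathfrak n_u^{\otimes j}$ for $\|u\|_\infty^2\le cL$. The part of degree $n$ consists of the terms with $n$ open strands, so it has $j\ge n$. A connected family has diameter at most $\sum_i\ell(\sigma_i)$. This proves the bounds for $n\ge2$. For real $\alpha$ the vertices are real, by time reversal.

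**Step 2: The first-order term.** By (4.2), the terms with $j\ge3$ have thermal size $L^{-2}$. For a graph with $i$ nodes and $e(G)$ edges,
$$
A(G)=(z-\theta)^i-e(G)\,z^2(z-\theta)^{i-2}+O\big(\kappa^i\,e(G)(e(G)-1)\big).
$$
This is an identity if $e(G)\le1$, and it follows from Lemma 4.2 otherwise.

Insert it in the terms with $j\le2$. For $j=2$ we have $\mathcal A^c=\mathbb E[A(G)-A(G^\circ)]$, where $G^\circ$ omits the edges between the two strands. The terms without an edge give $W^{\rm id}_\alpha$. In the terms with one marked edge, the remaining legs sum to $K_\alpha$, and they give $W^{\rm pair}_\alpha$. This has thermal size $L^{-1}$ by Lemma A.1. The remainder is bounded by $C\kappa^i\sum_{e\ne e'}f_ef_{e'}$, where $e$ joins the two strands if $j=2$.

**Step 3: Two collisions.** Strands with $\ell>\log^2L$ contribute negligibly, by Lemma 4.4. It therefore suffices to prove $\int f_ef_{e'}\prec L^{-2}|\Lambda|$ for fixed durations and a fixed choice of $e\ne e'$.

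Let $X_e$ be the difference of the two legs of $e$. In case (b), $f_e\le\int_0^1\bar v(X_e(t))\,dt$ with $\bar v=v_L$. In case (a), the same holds with $\bar v=L^2\mathbf 1_{\{|x|\le CL^{-1}\log L\}}$, unless a leg moves farther than $L^{-1}\log L$ within a time $L^{-2}$. That exception has negligible weight. In both cases $\|\bar v\|_{L^1}\prec L^{-1}$.

The integral of a single factor $\bar v(X_e(t))$ over the strands carrying $e$ is at most $C\|\bar v\|_{L^1}|\Lambda|$. For two strands this follows by translating one of them. Within one strand it follows from the boundedness of $p^i(x,y)$ for $i\ge1$. If $e$ joins two strands and $e'$ does not, apply these two facts in turn.

In the remaining cases, condition on everything except the interior of a leg in $e'\setminus e$. This leg is a bridge, and its density at time $t'$ is at most $C\hat t'^{-3/2}$, where $\hat t'=\min(t',1-t')$. The roles of $e$ and $e'$ can be exchanged. The geometric mean of the two resulting bounds is
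$$
\int\bar v(X_e(t))\,\bar v(X_{e'}(t'))\le C\|\bar v\|_{L^1}^2|\Lambda|\,(\hat t\hat t')^{-3/4},
$$
which is integrable in $t,t'$. $\square$

## 5. Kernel domination and a priori bounds

Throughout this section $|\alpha|\le C_*/L$, for an arbitrary fixed $C_*$.

**Proposition 5.1.** *For large $L$ we have $Z<\infty$, $\mathcal N\prec L^3$ and $\|\varphi\|_\tau\prec\tau^{-3/16}$.*

**Lemma 5.2.** *For large $L$ we have $Z<\infty$ and $\mathcal N\prec L^3$. The largest number of particles in a cube of side $\sqrt L$ is $\prec L^{9/4}$.*

*Proof.* In the Feynman–Kac representation, $Z/Z_{\rm free}=\mathbb E_0[z^{\mathcal N}\prod_e(1-f_e)]$. Given their lifted endpoints, the free legs are independent bridges. Let $N_>$ count the legs with displacement larger than $\log L$. Sort the other legs into $O(L^3\log^3L)$ classes, by locating both the starting point and the displacement in cubes of side about one. We claim that a class of $n$ legs satisfies, given the endpoints,
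$$
\mathbb E\prod_e(1-f_e)\le e^{-2c\chi(n)},\qquad\chi(n)=\min\{n,\,n(n-1)/L\}. \tag{5.1}
$$

To prove this, decrease the interaction. Replace $v$ by $\min(v,1)$, keep only the times in $[1/4,3/4]$, and call the resulting pair energies $Y_e$. The bridge densities give $\mathbb EY_e\asymp L^{-1}$. If $e\ne e'$ share a leg, conditioning on it gives $\mathbb EY_eY_{e'}\le CL^{-2}$. The Markov property gives
$$
\mathbb EY_e^2\le C\,\mathbb EY_e\int_0^1L^{-1}\min(R^{-3},t^{-3/2})\,dt\le\frac{C}{LR}\,\mathbb EY_e\le C\,\mathbb EY_e .
$$
Each edge therefore has probability $\asymp L^{-1}$.

We use Suen's inequality in the form of [Jan98, Theorem 2]. For indicators $I_e$ with a dependency graph $\sim$,
$$
\mathbb P(\text{all }I_e=0)\le\exp\Big(-\sum_e\mathbb EI_e+e^{2\delta_*}\sum_{\{e,e'\}:\,e\sim e'}\mathbb EI_eI_{e'}\Big),\qquad\delta_*=\max_e\sum_{e'\sim e}\mathbb EI_{e'} .
$$
Here $e\sim e'$ means that the pairs share a leg. For $n\le c'L$ with $c'$ small, the exponent is at most $-c''n(n-1)/L$. For larger $n$, split the class into groups of $\lfloor c'L\rfloor$ legs and drop the interaction between groups. This proves (5.1).

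Let $\mathcal X=\sum\chi(n)$, summed over the classes. Since $\alpha n-c\chi(n)\le C/L$ for all $n$,
$$
\frac Z{Z_{\rm free}}\,\mathbb E\,e^{c\mathcal X+N_>}\le e^{CL^2\log^3L}\,\mathbb E_0e^{2N_>}.
$$
The last expectation equals $\exp\sum_ii^{-1}\operatorname{Tr}((p+p')^i-p^i)$, where $p'$ is $e^2-1$ times the part of the heat kernel with displacement larger than $\log L$. The kernel $p'$ is negligible in $L^1\cap L^\infty$, and $\int p=e^{-1/L^2}$. So this expectation is at most $2$. In particular $Z<\infty$.

For a lower bound on $Z$, restrict (3.2) to $\|u\|_\infty\le\log L$. Proposition 4.1 gives $Z/Z_{\rm free}\ge e^{-CL^2\log^4L}$. Hence $\mathcal X+N_>\prec L^2$.

Finally, $n\le1+\chi(n)+\sqrt{L\chi(n)}$. Any $q$ classes therefore contain at most $q+\mathcal X+\sqrt{qL\mathcal X}$ legs. A cube of side $\sqrt L$ meets $q\prec L^{3/2}$ classes, and $\Lambda$ meets $q\prec L^3$. $\square$

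**Lemma 5.3.** *The kernels $\gamma^{(k)}$ are nonnegative, and*
$$
\gamma^{(k)}(X;Y)\le z\,(p_{x_1}\gamma^{(k)})(X;Y)+z\sum_{j=1}^kp(x_1,y_j)\,\gamma^{(k-1)}(X\setminus x_1;Y\setminus y_j).
$$
*The corresponding inequality holds in each of the $2k$ variables.*

*Proof.* We have
$$
\gamma^{(k)}(X;Y)=\frac1Z\sum_n\frac{z^{n+k}}{n!}\sum_{\pi\in S_{n+k}}\int_{\Lambda^n}e^{-H_{n+k}}\big((X,X');\pi(Y,X')\big)\,dX' .
$$
Drop all interactions of the leg starting at $x_1$, which increases the integrand. If this leg ends at a point of $X'$, we obtain the first term. If it ends at $y_j$, we obtain the $j$-th term of the sum. $\square$

*Proof of Proposition 5.1.* Apply Lemma 5.3 $J=\lceil L\rceil$ times in each variable. Both $z^J$ and the kernel of $\sum_{i=1}^Jz^ip^i$ are bounded. Thus
$$
\|\gamma^{(k)}\|_{L^\infty}\le C_k\big\|(p^J)^{\otimes k}\gamma^{(k)}(p^J)^{\otimes k}\big\|_{L^\infty}+C_k\|\gamma^{(k-1)}\|_{L^\infty}.
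$$
The first kernel on the right belongs to a positive operator, so its supremum is attained on the diagonal. If $f\ge0$ and $\int f\le1$, then $|f\rangle\langle f|$ is bounded by multiplication by $f$. The supremum is therefore at most
$$
\mathbb E\Big(\sup_x\sum_ip^J(x,X_i)\Big)^k\prec(L^{-3/2}L^{9/4})^k ,
$$
where the $X_i$ are the particle positions and we used Lemma 5.2. By induction, $\|\gamma^{(k)}\|_{L^\infty}\prec L^{3k/4}$.

By (3.3), $\partial^j\psi(x)\prec L^{3/8}$ for every $j$. Sobolev embedding with a large exponent gives $\|\psi\|_{C^2}\prec L^{3/8}$. Since $\|\varphi\|_\tau\asymp\|\psi\|_{C^2}$, the proposition follows. $\square$

## 6. The truncated flow

In this section and the next, $\nu$ is an arbitrary admissible family on $\mathbb T^3$. Define $\nabla V$ by $\mathrm DV[f]=2\operatorname{Re}\langle f,\nabla V\rangle$. For a vertex of degree $n\ge1$, set
$$
\|V\|_t=t^{5/4}\sup_{\|\varphi\|_t\le1}\|\nabla V(\varphi)\|_\infty .
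$$
With $\xi$ Gaussian of covariance $e^{-th}$, let
$$
\Delta_tV=\tfrac12\mathbb E\,\mathrm D^2V[\xi,\xi],\qquad\mathcal B_t(V,V')=\operatorname{Re}\langle\nabla V,e^{-th}\nabla V'\rangle .
$$
We solve Polchinski's equation order by order:
$$
\partial_tV^r_t=\Delta_tV^r_t-\sum_{i+j=r}\mathcal B_t(V^i_t,V^j_t),\qquad V^r_\tau=W^{(r)}. \tag{6.1}
$$
Let $V^{r,n}_t$ be the part of degree $n$. By induction it vanishes for $n>r+1$. The $V^r_t$ are the formal Taylor coefficients in $y$ of $-\log\mathbb E\exp(-\sum_ry^rW^{(r)}(\varphi+\xi))$, where now $\xi$ has covariance $C_\tau-C_t$. In particular $V^2_\infty$ is (2.4), and $\mathfrak m=\widehat V^{2,1}_\infty(0)$.

**Proposition 6.1.** *For fixed $r,n\ge1$ and $\tau\le t\le1$,*
$$
\|V^{r,n}_t\|_t\prec t^{r/2}. \tag{6.2}
$$
*The bound $\mathfrak m-b\prec1$ holds under the size bounds of (A1) alone. In the setting of Theorem 2.6, writing $[X]=X-X'$,*
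$$
\|[V^{r,n}_t]\|_t\prec t^{r/2}(\tau/t)^{1/2}. \tag{6.3}
$$

*Proof.* **Step 1: Basic bounds.** For $\tau\le s\le t\le1$ and $V$ of degree $n$,
$$
\|V\|_t\le(s/t)^{(n-3)/2}\|V\|_s,\qquad t\|\Delta_tV\|_t\prec\|V\|_t,\qquad t\|\mathcal B_t(V,V')\|_t\le C\|V\|_t\|V'\|_t. \tag{6.4}
$$
The first bound follows from $\|\varphi\|_s\le(s/t)^{1/4}\|\varphi\|_t$. The second follows by polarization from $t\,\mathbb E\|\xi\|_t^2\prec1$, for $\xi$ of covariance $e^{-th}$. For the third, use
$$
2\nabla\mathcal B_t(V,V')=\mathrm D\nabla V[e^{-th}\nabla V']+\mathrm D\nabla V'[e^{-th}\nabla V]
$$
and $\|e^{-th}f\|_t\le Ct^{1/4}\|f\|_\infty$. Similarly $\|\Sigma_t[V]\|_t\prec\|V\|_t$. For $t\ge1$ we keep the norm of scale $1$. The operations $\Delta_t$ and $\mathcal B_t$ then have norm $O(e^{-t})$.

**Step 2: First order.** We have $V^{1,2}_t=W_2$ and $V^{1,1}_t=Q-\Sigma_t[W_2]$. The kernel of $Q$ is even, has integral zero and has size $\tau^{-1/2}$. Taylor expansion of the fields, to second order for $Q$ and to first order for $W_2$, gives
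$$
\|Q\|_t+\Big\|W_2-\frac g2\int|\varphi|^4\Big\|_t\le C\tau^{1/2}.
$$
The local quartic term has norm $gt^{1/2}$. This proves (6.2) and (6.3) for $r=1$.

**Step 3: Induction.** We proceed upward in $r$ and, for fixed $r$, downward in $n$. Let $\mathcal S^{r,n}_s$ be the degree-$n$ part of the right side of (6.1). By (6.4), $s\|\mathcal S^{r,n}_s\|_s\prec s^{r/2}$. By (A1) and (A2), $\|V^{r,n}_\tau\|_\tau\prec\tau^{r/2}$. Therefore
$$
\|V^{r,n}_t\|_t\prec t^{r/2}\Big[(\tau/t)^{(r+n-3)/2}+\int_\tau^t(s/t)^{(r+n-3)/2}\frac{ds}s\Big].
$$
Since $r+n\ge3$, this proves (6.2). The source $\mathcal S^{2,1}$ does not involve $b$, so $\mathfrak m-b=\int_\tau^\infty\widehat{\mathcal S}^{2,1}_s(0)\,ds\prec1$.

For differences, the integrand gains a factor $(\tau/s)^{1/2}$. This gives the induction step for (6.3) whenever $r+n\ge4$. Only $(r,n)=(2,1)$ remains.

**Step 4: The mass.** The cases $r=1$, $(2,3)$ and $(2,2)$ give $\|[\mathcal S^{2,1}_s]\|_s\prec(\tau/s)^{1/2}$ for $s\le1$, and the bound $e^{-s}\tau^{1/2}$ for $s\ge1$. A multiplier $P$ satisfies $|\widehat P(0)|\le s^{-1}\|P\|_s$ for $s\le1$. Since the renormalized masses agree,
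$$
[\widehat V^{2,1}_t(0)]=-\int_t^\infty[\widehat{\mathcal S}^{2,1}_s(0)]\,ds\prec(\tau/t)^{1/2}. \tag{6.5}
$$

Now let $P=[\mathcal S^{2,1}_s]$, or let $P=[V^{2,1}_\tau]$ and $s=\tau$. Its kernel is a connected combination of finitely many bare kernels and heat kernels at times at most $s$. For every $\delta>0$, its total variation outside $|x|\le\tau^{-\delta}\sqrt s$ is thus negligible. Let $\chi_x$ be a smooth cutoff around $x$ at that scale. Up to a negligible error,
$$
(P-\widehat P(0))\varphi(x)=P\big(\chi_x\,(\varphi-\varphi(x))\big)(x),\qquad
\|\chi_x(\varphi-\varphi(x))\|_s\le C\tau^{-\delta}(s/t)^{3/4}\|\varphi\|_t .
$$
Hence $\|P-\widehat P(0)\|_t\prec(t/s)^{1/2}\|P\|_s$, again up to a negligible error. The nonconstant part of the multiplier $[V^{2,1}_t]$ therefore has norm
$$
\prec(t/\tau)^{1/2}\tau+\int_\tau^t(t/s)^{1/2}(\tau/s)^{1/2}\,ds\prec t\,(\tau/t)^{1/2}.
$$
Together with (6.5), this proves (6.3). $\square$

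## 7. Large fields and proof of the comparison theorem

Let $\mathbb P$ be the law of $\varphi_t=\int_t^\infty e^{-sh/2}\,d\mathsf B_s$, $t\ge\tau$, where $\mathsf B$ is a complex cylindrical Brownian motion. Then $\varphi_t\sim\mu_t$. Under $\mathbb Q=\varrho(\varphi_\tau)\mathbb P$ we have $\varphi_\tau\sim\nu$. For $s\ge t$, the field $\varphi_s-e^{-(s-t)h}\varphi_t$ is $\mathbb P$-independent of $(\varphi_{t'})_{t'\le t}$. It therefore has the same Gaussian law under $\mathbb Q$, and
$$
\sup_{t\le s\le2t}\|\varphi_s\|_s\le C\|\varphi_t\|_t+O_\prec(1). \tag{7.1}
$$
By (A3), all field norms below are thus $\prec\tau^{-C}$. Events of negligible probability can therefore be ignored in expectations.

Fix $0<\delta_0<1$, take $T\asymp\tau^{\delta_0}$, and let $V_t=\sum_{r\le r_0}V^r_t$ with $r_0=r_0(\delta_0)$ large. For $\tau\le t\le T$ and $\|\varphi\|_t\le3t^{-1/5}$, (6.2) gives
$$
t^{5/4}\|\nabla V^r_t(\varphi)\|_\infty\prec t^{r/10}\|\varphi\|_t,\qquad
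t^{5/4}\|\mathrm D\nabla V^r_t(\varphi)[f]\|_\infty\prec t^{r/10}\|f\|_t . \tag{7.2}
$$
Let $\pi_T$ be the probability measure proportional to $\mathbf 1_{\{\|\varphi\|_T\le T^{-1/5}\}}e^{-V_T}\mu_T$. Consider the equation
$$
\varphi_s=\varphi_t+\xi_{s,t}-\int_s^te^{-s'h}\nabla V_{s'}(\varphi_{s'})\,ds',\qquad\tau\le s\le t. \tag{7.3}
$$
Here $\xi_{\cdot,t}$ is independent of $\varphi_t$ and has the $\mathbb P$-law of $\varphi_\cdot-\varphi_t$. The equation runs toward smaller $s$, and the drift is switched off once $\|\varphi_s\|_s$ reaches $3s^{-1/5}$.

We call two laws *close* if their ratio is $1+O(\tau^{10})$ on an event that is overwhelming for both.

**Proposition 7.1.** *On the scales $[\tau,T]$, $\mathbb Q$ is close to the law $\widetilde{\mathbb Q}$ of the solution of (7.3) with $t=T$ and $\varphi_T\sim\pi_T$. Under $\widetilde{\mathbb Q}$,*
$$
\|\varphi_s\|_s\prec1,\qquad\|\varphi_s-\varphi_T-\xi_{s,T}\|_s\prec(sT)^{1/4}. \tag{7.4}
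$$
*For every $\delta>0$, after passing to a law close to $\mathbb Q$ and enlarging the probability space,*
$$
\varphi_s=\xi_s+\beta_s,\qquad\xi_s\sim\mu_s,\qquad\|\beta_s\|_s\prec\tau^{-\delta}s^{1/4},\qquad\tau\le s\le T. \tag{7.5}
$$

Since $\delta$ is arbitrary, the factor $\tau^{-\delta}$ can be absorbed into $\prec$ in any conclusion about $\mathbb Q$. The proof uses two lemmas.

**Lemma 7.2.** *Let $\tau\le t\le T$ and fix $\varphi_t$ with $\|\varphi_t\|_t\le2t^{-1/5}$. Let $\widetilde{\mathbb P}_t$ be the law of (7.3), and let $\Omega_t$ be the event that $\|\varphi_s\|_s<3s^{-1/5}$ on $[\tau,t]$. Under $\widetilde{\mathbb P}_t$,*
$$
\sup_s\|\varphi_s\|_s\le\tfrac54(\|\varphi_t\|_t+\Xi),\qquad\Xi=\sup_s\|\xi_{s,t}\|_s\prec1, \tag{7.6}
$$
*and $\Omega_t$ is overwhelming, uniformly in $\varphi_t$. On $\Omega_t$,*
$$
\varrho(\varphi_\tau)\,d\mathbb P(\,\cdot\mid\varphi_t)=(1+O(\tau^{10}))\,\mathcal Z^{-1}e^{-V_t(\varphi_t)}\,d\widetilde{\mathbb P}_t . \tag{7.7}
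$$

*Proof.* The bound on $\Xi$ follows from Gaussian moments, Sobolev embedding and Doob's inequality on dyadic intervals. For $s\le s'$ we have $\|e^{-s'h}f\|_s\le Cs^{1/4}\|f\|_\infty$. By (7.2), the function $y(s)=s^{-1/4}\|\varphi_s\|_s$ therefore satisfies
$$
y(s)\le y(t)+s^{-1/4}\Xi+C_\delta\tau^{-\delta}\int_s^t(s')^{1/10}y(s')\frac{ds'}{s'} .
$$
For small $\delta$ the integral kernel has total mass $o(1)$. This gives (7.6). If $\Xi\le T^{-1/5}/5$, then (7.6) implies $\Omega_t$.

The error in Polchinski's equation is
$$
\mathcal R_s=\partial_sV_s-\Delta_sV_s+\mathcal B_s(V_s,V_s)=\sum_{i,j\le r_0,\ i+j>r_0}\mathcal B_s(V^i_s,V^j_s).
$$
On $\Omega_t$, (7.2) gives $\mathcal R_s(\varphi_s)\prec s^{r_0/10-3}$. By (A1), the omitted bare vertices contribute at most $\tau^{-2}\sum_{n>r_0+1}(C\tau^{1/10})^n$. Both quantities are $O(\tau^{10})$ for large $r_0$.

Let $\mathsf N$ be the martingale $\int\mathrm DV_s[d\varphi_s]$, run from $t$ down to $\tau$ and stopped when the bound defining $\Omega_t$ fails. On $\Omega_t$, Itô's formula gives
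$$
-V_\tau(\varphi_\tau)=-V_t(\varphi_t)-\mathsf N-\tfrac12\langle\mathsf N\rangle+\int_\tau^t\mathcal R_s\,ds .
$$
The bracket $\langle\mathsf N\rangle$ is bounded. By Girsanov's theorem, $e^{-\mathsf N-\langle\mathsf N\rangle/2}$ is the density of $\widetilde{\mathbb P}_t$. This proves (7.7). $\square$

The next lemma uses the sign of the coupling. Put $\mathsf G_t=C_t-C_{2t}=\int_t^{2t}e^{-sh}ds$. Then $\|\mathsf G_tf\|_t\le Ct^{5/4}\|f\|_\infty$ and $\mathsf G_tC_t^{-1}=1-e^{-th}$.

**Lemma 7.3 (Maximum principle).** *There are $C,t_0>0$ such that, if $\tau\le t\le t_0$ and $\|\varphi\|_t\le t^{-1/5}$, then*
$$
t^{1/2}\|\varphi\|_t^3\le C\big\|(1-e^{-th})\varphi+\mathsf G_t\nabla W_2(\varphi)\big\|_t .
$$

*Proof.* Let $H=\|\varphi\|_t>0$, and let $E$ be the norm on the right. We may assume $E\le t^{1/2}H^3$. Then
$$
\|(1-e^{-th})\varphi\|_t\le Ct^{1/2}H^3\le Ct^{1/10}H.
$$
Put $H_0=t^{1/4}\|\varphi\|_\infty$. Since $\|e^{-th}\varphi\|_t\le CH_0$, we obtain $H_0\ge cH$.

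Choose a maximum point $x$ of $|\varphi|$ and rotate the phase so that $\varphi(x)>0$. Let $\Psi(y)=t^{1/4}\varphi(x+\sqrt t\,y)$, and let $P$ be the heat kernel probability measure at time one on $\mathbb R^3$. Since $|\Psi|\le H_0=\Psi(0)$,
$$
t^{1/4}\operatorname{Re}(1-e^{-th})\varphi(x)\ge e^{-t}\int(H_0-\operatorname{Re}\Psi)\,dP\ge\frac{e^{-t}}{2H_0}\int|\Psi-H_0|^2\,dP\ge0. \tag{7.8}
$$
The left side is at most $Ct^{1/10}H_0$, and $\Psi/H_0$ is uniformly Lipschitz. So $\Psi/H_0\to1$ on bounded sets as $t\to0$, uniformly over the fields considered.

Now $t^{1/4}\mathsf G_t\nabla W_2(\varphi)(x)$ is $t^{1/2}$ times the integral of $\Psi(y_1)\Psi(y_2)\overline{\Psi(y_3)}$ against a complex measure. This measure has bounded total variation, bounded first moment and total mass $g(1+O(t))$. For small $t$ the real part is therefore at least $\frac g2t^{1/2}H_0^3$. Adding (7.8) gives $E\ge ct^{1/2}H^3$. $\square$

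*Proof of Proposition 7.1.* Let $E_t$ be the event that $\|\varphi_s\|_s\le s^{-1/5}$ on $[\tau,t]$. By (A3), $E_\tau$ is overwhelming under $\mathbb Q$. We propagate this to $E_T$.

Lemma 7.2 has two consequences. The measure $\mathcal Z^{-1}e^{-V_t}\mu_t$ gives mass at most $2$ to $\{\|\varphi\|_t\le2t^{-1/5}\}$. Also, the $\mathbb Q$-law of $\varphi_t$ on $E_t$ is at most twice this measure.

Take $f=c\,t^{1/4+j/2}\partial_x^j\mathsf G_t(x,\cdot)$, with $j\le3$ and $c\in\{\pm1,\pm\mathrm i\}$. Then
$$
\|f\|_t+t^{-5/4}\|f\|_{L^1}+\langle f,C_t^{-1}f\rangle\le C.
$$
For $\|\varphi\|_t\le t^{-1/5}$, (7.2) gives $V_t(\varphi+f)-V_t(\varphi)=2\operatorname{Re}\langle f,\nabla V_t(\varphi)\rangle+O(1)$. Translation by $f$ maps this ball into the ball of twice the radius. The Cameron–Martin formula therefore yields
$$
\mathbb E_{\mathbb Q}\Big[\mathbf 1_{E_t}\exp\big(-2\operatorname{Re}\langle f,C_t^{-1}\varphi_t+\nabla V_t(\varphi_t)\rangle\big)\Big]\le C .
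$$
By Sobolev embedding,
$$
\mathbf 1_{E_t}\big\|(1-e^{-th})\varphi_t+\mathsf G_t\nabla V_t(\varphi_t)\big\|_t\prec1 .
$$

Let $H=\|\varphi_t\|_t$. On $E_t$, Lemma 7.3 and (6.2) give
$$
t^{1/2}H^3\le O_\prec(1)+C_\delta\tau^{-\delta}\big(t^{1/2}H+t(1+H)^5\big).
$$
If $t^{-1/6}\le H\le t^{-1/5}$ and $\delta$ is small, the last term is $o(t^{1/2}H^3)$. Hence $\mathbf 1_{E_t}H\prec t^{-1/6}$. This improves on $t^{-1/5}$ by a power of $\tau$, because $t\le T$. By (7.1), $\mathbb Q(E_t\setminus E_{\min(2t,T)})$ is negligible, uniformly in $t$. After $O(\log\tau^{-1})$ steps we find that $E_T$ is overwhelming. Then (7.7) shows that $\mathbb Q$ and $\widetilde{\mathbb Q}$ are close.

This argument also applies with $T_1=\tau^{\delta}$ in place of $T$, for arbitrarily small $\delta$. By (7.6), $\sup_{s\le T}\|\varphi_s\|_s\le\tau^{-\delta}$ on an overwhelming event. This is the first bound in (7.4). It implies $\|\nabla V_s(\varphi_s)\|_\infty\prec s^{-3/4}$, and integrating the drift gives the second.

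For (7.5), use (7.4) at the scale $T_1$. Let $\xi_s$ be the sum of $\xi_{s,T_1}$ and an independent field with law $\mu_{T_1}$. Then $\|\beta_s\|_s\prec(s/T_1)^{1/4}$. $\square$

*Proof of Theorem 2.6.* Take $T=\tau^{1/10}$ and the same $r_0$ for both measures.

**Step 1: The scale $T$.** A vertex of degree $n\ge1$ satisfies $|V(\varphi)|\le CT^{-3/2}\|V\|_T\|\varphi\|_T^{2n}$. By (6.3), $V_T-V'_T$ is constant on $\{\|\varphi\|_T\le T^{-1/5}\}$ up to an error $\prec\tau^{1/2}T^{-12/5}$. Hence
$$
d\pi_T/d\pi'_T=1+O(\tau^{1/4}). \tag{7.9}
$$
It remains to compare $\nu$ with $\pi_T$, and likewise $\nu'$ with $\pi_T'$.

**Step 2: Laws and correlations.** The covariance of $\xi_{\tau,T}$ is at most $\min(T,h^{-1})$, and
$$
\operatorname{Tr}[h^{-1}\min(T,h^{-1})]\le CT^{1/2}.
$$
So (7.4) gives $\|\varphi_\tau-\varphi_T\|_{H^{-1}}\prec T^{1/4}$. With (7.9), this bounds $d_{\rm BL}$.

Let $\varphi^*$ be an independent copy of the process, and let $s,s'\in\{\tau,T\}$. By (7.5), each field is a Gaussian field of covariance at most $h^{-1}\in\mathfrak S^2$ plus a remainder that is $\prec\tau^{-\delta}$ in $L^\infty$. By (7.4), $\varphi_\tau-\varphi_T$ is $\xi_{\tau,T}$ plus a remainder that is $\prec T^{1/4}$ in $L^\infty$. Condition on one copy and use Gaussian moments in the other. This gives
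$$
\langle\varphi_s,\varphi^*_{s'}\rangle\prec1,\qquad\langle\varphi_\tau-\varphi_T,\varphi^*_{s'}\rangle\prec T^{1/4}.
$$
The squared Hilbert–Schmidt distance between the correlation operators of $\varphi_\tau$ and $\varphi_T$ is
$$
\mathbb E\big[|\langle\varphi_\tau,\varphi^*_\tau\rangle|^{2k}-2|\langle\varphi_\tau,\varphi^*_T\rangle|^{2k}+|\langle\varphi_T,\varphi^*_T\rangle|^{2k}\big]\prec T^{1/4}.
$$
Passing to a close law changes each expectation by $O_\prec(\tau^{10})$. Thus $\|\gamma^{(k)}_\nu-\gamma^{(k)}_{\pi_T}\|_{\mathfrak S^2}\prec\tau^{1/80}$. Moreover $\|\gamma^{(k)}_{\pi_T}\|_{\mathfrak S^2}\prec1$, so (7.9) gives $\|\gamma^{(k)}_{\pi_T}-\gamma^{(k)}_{\pi'_T}\|_{\mathfrak S^2}\prec\tau^{1/4}$.

**Step 3: The Wick square.** Let $I_t=\mathbb E\langle\varphi_t,M\varphi_t\rangle-\operatorname{Tr}(MC_t)$. By Itô's formula for (7.3),
$$
I_\tau=I_T-2\int_\tau^T\mathbb E\operatorname{Re}\langle M\varphi_t,e^{-th}\nabla V_t(\varphi_t)\rangle\,dt+O(\tau).
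$$
Replacing $V_t$ by $V^1_t$ changes the integrand by $O_\prec(t^{-1/2})$. Replacing $\varphi_t$ by $\xi_t$ as in (7.5) changes it by $O_\prec(t^{-3/4})$. Since $V^{1,1}_t+\Sigma_t[W_2]=Q$, Gaussian integration by parts gives
$$
\mathbb E\langle M\xi_t,e^{-th}\nabla V^1_t(\xi_t)\rangle=\operatorname{Tr}(MQe^{-th}C_t).
$$
Therefore $I_\tau=I_T-\operatorname{Tr}[MQ(C_\tau^2-C_T^2)]+O_\prec(T^{1/4})$.

Since $|\widehat Q(k)|\le C\tau^{1/2}|k|^2$, we have $\operatorname{Tr}(MQC_T^2)=O((\tau/T)^{1/2})$. Replacing $M$ by $1$ in $I_T$ costs $O_\prec(\tau T^{-3/2})$. Hence
$$
\mathcal M_M(\nu)=\int\|\varphi\|_{L^2}^2\,d\pi_T-\operatorname{Tr}C_T+O_\prec(\tau^{1/40}).
$$
The integral is $\prec T^{-1/2}$, so (7.9) completes the proof. $\square$

## 8. Derivation of the $\Phi^4_3$ measure

*Proof of Proposition 2.1.* We show that $\nu^\tau_{g,m}$ is admissible. Here $W_2=\frac g2\int|\varphi|^4$, $Q=0$ and $b=m+2g^2\int C_\tau^3$, so (A1) and (A2) hold. The field $:\!|\xi|^2\xi\!:$ has covariance $2C_\tau(x-y)^3$. The variance term in (2.4) thus contributes $-2g^2\int C_\tau^3$, and $\mathfrak m=m$.

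To prove (A3), write the action, up to a constant, as $\frac g2\int|\varphi|^4-\varkappa\int|\varphi|^2$, with $\varkappa\asymp\tau^{-1/2}$. By Jensen's inequality, the density relative to $\mu_\tau$ is at most $e^{C/\tau}$. Gaussian tails then give the crude bound $\|\varphi\|_\tau\prec\tau^{-1/2}$. Let $J=\varkappa\varphi+\sqrt\varkappa\,\zeta$, with $\zeta$ an independent white noise on $\mathbb T^3$. Then $\|\mathsf G_\tau J\|_\tau\prec1$. Given $J$, the law of $\varphi$ is the case $s=1$ of
$$
d\nu_s\propto\exp\Big(-\frac g2\int|\varphi|^4+2s\operatorname{Re}\langle J,\varphi\rangle\Big)d\mu_\tau .
$$

Let $w_s$ be the mean of $\nu_s$. It is continuous in $s$, and $w_0=0$. By [BL76, Theorem 5.1], multiplying a Gaussian measure by a log-concave density does not increase the centered absolute moments, of order at least one, of linear functionals. Hence $\|\varphi-w_s\|_\tau\prec1$ under $\nu_s$, uniformly in $J$. Integration by parts gives $\mathbb E_{\nu_s}[C_\tau^{-1}\varphi+g|\varphi|^2\varphi]=sJ$. Apply $\mathsf G_\tau$ and expand around $w_s$, using the same moment bounds:
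$$
\|(1-e^{-\tau h})w_s+\mathsf G_\tau\nabla W_2(w_s)\|_\tau\le\|\mathsf G_\tau J\|_\tau+C\tau^{1/2}(1+\|w_s\|_\tau).
$$

Work on the overwhelming event $\|\mathsf G_\tau J\|_\tau\le\tau^{-1/20}$. By Lemma 7.3, which does not use (A3), the bound $\|w_s\|_\tau\le\tau^{-1/5}$ implies $\|w_s\|_\tau\le C\tau^{-11/60}$. By continuity the latter bound holds up to $s=1$. Since $11/60<3/16$, (A3) follows.

Now apply Theorem 2.6 with $M=M'=1$ and sum over dyadic cutoffs. The measures, the correlation operators and the expected Wick squares are Cauchy, locally uniformly in $(g,m)$. The bounds on higher correlations give uniform integrability. So the limiting operators are the correlations of the limiting measure. $\square$

*Proof of Theorem 2.3.* We use $\Pi=\alpha_1p+\Pi'$ from Lemma A.1. Fix $C_*>4g\rho_c$ and let $|\alpha|\le C_*/L$.

**Step 1: Choice of the chemical potential.** Substituting $u=S\psi$ and rescaling turns a vertex of degree $n$ and thermal size $Y$ into a vertex of size $L^{3-n}Y$. Propositions 4.1 and 5.1 therefore give (A1) and (A3) for the law $\nu$ of $\varphi$. By Lemma A.1, its coupling tends to $g$, uniformly in $\alpha$.

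In the free gas, $Ku+K^{1/2}\zeta$ has the law of $\Phi$. So the degree-one part of $\mathbb E_0W^{\rm pair}_0(\cdot+u)$ is $K\Pi K$. The degree-one part of $W^{\rm id}_\alpha$ is $-\alpha KpK$, up to thermal size $\alpha^2$. Hence
$$
b+Q=L^2(KS)^2\big((\alpha_1-\alpha)p+\Pi'\big)+(\text{a vertex of size}\prec1). \tag{8.1}
$$
In particular $b=L^2(\alpha_1-\alpha)+O_\prec(1)$. Proposition 4.1 also gives $\partial_\alpha b=-L^2+O(L)$.

The difference $\mathfrak m-b$ is a linear function of $W_3$ plus a quadratic function of $(Q,W_2)$. By Proposition 6.1, it is $\prec1$ whenever $Q,W_2,W_3$ have sizes $\tau^{-1/2},1,\tau$ and $\widehat Q(0)=0$. The triple $L^{-1}\partial_\alpha(Q,W_2,W_3)$ also has these properties. By polarization, $\partial_\alpha(\mathfrak m-b)\prec L$. Thus
$$
\mathfrak m=L^2(\alpha_1-\alpha)+O_\prec(1),\qquad\partial_\alpha\mathfrak m=-L^2(1+o(1)).
$$
Let $\alpha_\lambda$ be the unique zero of $\mathfrak m$ in $|\alpha|\le C_*/L$, and define
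$$
\vartheta_\lambda=\alpha_\lambda/\lambda-1 .
$$
Since $\alpha_\lambda-\alpha_1\prec L^{-2}$, it has the stated asymptotics.

From now on $\alpha=\alpha_\lambda-\lambda m$. Then $\mathfrak m=m+o(1)$ and $b\prec1$, so $\nu$ is admissible. Compare it with the regularized $\Phi^4_3$ measure that has the same cutoff, coupling and mass. Theorem 2.6 and Proposition 2.1 give, for any $M$ as in Section 2.4,
$$
\gamma^{(k)}_\nu\to\gamma^{(k)}_{\nu_{g,m}}\ \text{ in }\mathfrak S^2,\qquad\mathcal M_M(\nu)\to\mathcal M(g,m). \tag{8.2}
$$

**Step 2: Reduced density matrices.** Let $\gamma_\lambda^{(k)}=\lambda^k\gamma^{(k)}$, regarded as an operator over $\mathbb T^3$. Both $\|\lambda\mathsf D\|_{\mathfrak S^2}$ and $\|\lambda p\|_{\mathfrak S^2}$ are $O(\lambda^{1/4})$. By (3.3), (8.2) and induction on $k$, the operators $\mathsf A^{\otimes k}\gamma^{(k)}_\lambda\mathsf A^{\otimes k}$ converge to $\gamma^{(k)}_{\nu_{g,m}}$ in $\mathfrak S^2$. The operator $p\mathsf A^{-1}=S/\theta$ is bounded and tends strongly to $1$. Hence
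$$
p^{\otimes k}\gamma^{(k)}_\lambda p^{\otimes k}\to\gamma^{(k)}_{\nu_{g,m}}\quad\text{in }\mathfrak S^2. \tag{8.3}
$$
Applying Lemma 5.3 once in each variable gives
$$
\|\gamma^{(k)}_\lambda\|_{\mathfrak S^2}\le z^{2k}\|p^{\otimes k}\gamma^{(k)}_\lambda p^{\otimes k}\|_{\mathfrak S^2}+C_k\|\lambda p\|_{\mathfrak S^2}\|\gamma^{(k-1)}_\lambda\|_{\mathfrak S^2}.
$$
By induction, $\limsup\|\gamma^{(k)}_\lambda\|_{\mathfrak S^2}\le\|\gamma^{(k)}_{\nu_{g,m}}\|_{\mathfrak S^2}$. Since $p\to1$ strongly, (8.3) identifies the weak limit of $\gamma^{(k)}_\lambda$. Weak convergence together with this norm bound proves (2.1).

**Step 3: The density.** The series $F$ represents the Husimi law as a mixture indexed by the particle number. The conditional mean of this index given $u$ is $\partial_\alpha\log B=-\partial_\alpha W$. Since $\mathcal N\prec L^3$, we may restrict to an overwhelming event, and (7.4) gives $\|u\|_\infty\prec1$. By Proposition 4.1 and $\alpha-\alpha_1\prec L^{-2}$,
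$$
\mathbb E\mathcal N=\mathbb EO_0+\mathbb EO_1+O_\prec(L),
$$
where
$$
O_0=-\partial_\alpha W^{\rm id}_\alpha\big|_{\alpha=0},\qquad O_1=-\big(\alpha_1\partial_\alpha^2W^{\rm id}_\alpha+\partial_\alpha W^{\rm pair}_\alpha\big)\big|_{\alpha=0}.
$$

With $M=pK^2S^2$, we have $\lambda O_0=\lambda N_{\rm free}+\langle\varphi,M\varphi\rangle-\operatorname{Tr}(MC_\tau)$. Let $Q_1=L^2(KS)^2\Pi'$, regarded as a multiplier on $\mathbb T^3$. By (8.1) and Lemma A.1, both $\widehat Q(k)$ and $\widehat Q_1(k)$ are $o(\tau^{1/2})|k|^2$. Since $\sum_k|k|^2\widehat C_\tau(k)^2\le C\tau^{-1/2}$,
$$
\operatorname{Tr}(MQC_\tau^2)=o(1),\qquad\operatorname{Tr}(MQ_1C_\tau^2)=o(1). \tag{8.4}
$$
By (8.2), $\lambda(\mathbb EO_0-N_{\rm free})\to\mathcal M(g,m)$.

It remains to prove $\mathbb EO_1=o(L^2)$. The polynomial $O_1$ has thermal size $L^{-1}$, so (7.5) gives $\mathbb EO_1=\mathbb E_0O_1+O_\prec(L^2\tau^{1/4})$. In the ideal gas with parameter $\alpha<L^{-2}$, the law of $u$ is proportional to $e^{-W^{\rm id}_\alpha}\mathrm{Law}_0(u)$, and
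$$
\mathbb E[-\partial_\alpha W^{\rm id}_\alpha]=\operatorname{Tr}\frac{zp}{1-zp},\qquad\mathbb EW^{\rm pair}_\alpha=\mathbb E\,U\Big(\Big(\frac z{1-zp}\Big)^{1/2}\zeta\Big).
$$
The derivatives of the right sides at $\alpha=0$ are $\operatorname{Tr}[p(1-p)^{-2}]$ and $\operatorname{Tr}[\Pi(1-p)^{-2}]$. Differentiate the left sides as well, and subtract the second identity from $\alpha_1$ times the first:
$$
\mathbb E_0O_1=\operatorname{Cov}_0\big(O_0,\,W^{\rm pair}_0-\alpha_1O_0\big)-\operatorname{Tr}\frac{\Pi'}{(1-p)^2}.
$$
The covariance equals $L^2\operatorname{Tr}(MQ_1C_\tau^2)$, which is $o(L^2)$ by (8.4). For the trace, write $(1-p)^{-2}=1+(2p-p^2)(1-p)^{-2}$. Since
$$
\sum_{k\in L^{-1}\mathbb Z^3}\frac{|k|^2\,\widehat p(k)}{(1-\widehat p(k))^2}\le CL^3,
$$
Lemma A.1 shows that the trace is $o(L^2)$. This proves (2.2).

**Step 4: The free energy.** We have $\partial_m\log Z_{\lambda,\vartheta_\lambda-m}=-\lambda\mathbb E\mathcal N$. Likewise, $-\partial_m\log z^\tau_{g,m}$ is the expectation of $\int:\!|\varphi|^2\!:$. All limits above are locally uniform in $m$, so integrating (2.2) gives (2.3). $\square$

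*Proof of Corollary 2.4.* For $\varepsilon=\lambda=1/\beta$, the dilation $x\mapsto\beta x$ turns (1.1) into $\beta$ times the stated grand-canonical Hamiltonian. Poisson summation gives
$$
(2\pi)^{-3}N_{\rm free}=\sum_{j\ge1}\sum_{x\in2\pi\mathbb Z^3}\frac{e^{-j\lambda-|x|^2/(4j\lambda)}}{(4\pi j\lambda)^{3/2}}=\rho_c\lambda^{-3/2}+(c_0+o(1))\lambda^{-1}.
$$
Now use (2.1) and (2.2), and divide by the volume $(2\pi\beta)^3$. $\square$

## Appendix A. Two-body scattering

Let $\Pi$ be the degree-one part of $\mathbb E_0U(\cdot+\Phi)$, a multiplier on $\Lambda$. Write $\Pi=\alpha_1p+\Pi'$, with $\widehat\Pi'(0)=0$.

**Lemma A.1.** *The vertex $U$ has thermal size $L^{-1}$. So do its Wick contractions with the identity or with uniformly bounded convolution kernels. Moreover,*
$$
\frac{2L\,U(1)}{|\Lambda|}\to g,\qquad L\alpha_1\to2g\rho_c,\qquad|\widehat\Pi'(k)|\le o(L^{-1})|k|^2,\qquad\operatorname{Tr}\Pi'=o(L^2).
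$$

*Proof.* The estimates below depend only on the range of $v_L$ and on its scattering length $a_L$. By monotone approximation we may therefore take $v_L$ bounded.

Let $X$ be the diffusion on $\mathbb R^3$ with generator $2\Delta$ and kernel $q_t$. Let $\varsigma$ be its killing time at rate $v_L$, and put $\omega(x)=\mathbb P_x(\varsigma<\infty)$. Then $1-\omega$ is the zero-energy scattering solution. Thus $\omega\le a_L/|x|$, with equality outside a ball containing the support, and $8\pi a_L=\int v_L(1-\omega)$ [LSSY05, Appendix C]. In case (a), $a_L=a/L$. In case (b), $\|\omega\|_\infty\le C/(LR)\to0$. In both cases $8\pi La_L\to g$.

The difference of the free and interacting kernels for the relative motion is
$$
d(x,y)=q_1(x-y)-e^{2\Delta-v_L}(x,y)=\mathbb E_x[q_{1-\varsigma}(X_\varsigma-y);\ \varsigma<1].
$$
Killing before time $1/2$ contributes at most $Ce^{-c|y|^2}\mathbb P_x(\varsigma\le1/2)$. This probability is at most $a_L/|x|$. For $|x|\ge2$ it is also at most $Ca_Le^{-c|x|^2}$, by the strong Markov property on the unit sphere. Time reversal handles the second half of the interval. Hence
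$$
0\le L\,d(x,y)\le C(|x|^{-1}+|y|^{-1})\,e^{-c(|x|^2+|y|^2)}. \tag{A.1}
$$

Fix $x\ne0$ and $t>0$. The Markov property gives
$$
\mathbb P_x(\varsigma\le t)=\omega(x)-\mathbb E_x\omega(X_t)+\mathbb E_x[\omega(X_t);\ \varsigma\le t].
$$
For any $\delta>0$, the last term is at most $a_L\mathbb E_x[|X_t|^{-1};|X_t|\le\delta]+a_L^2/(\delta|x|)$. It is therefore $o(a_L)$. Since $\int_0^\infty q_s(x)\,ds=(8\pi|x|)^{-1}$, we obtain $L\,\mathbb P_x(\varsigma\le t)\to g\int_0^tq_s(x)\,ds$. Also $|X_\varsigma|\le CR\to0$. Therefore
$$
L\,d(x,y)\to g\int_0^1q_t(x)\,q_{1-t}(y)\,dt\qquad\text{for all }x,y\ne0. \tag{A.2}
$$

The kernel of $p\otimes p-e^{-H_2}$ is the periodization of
$$
e^{-2/L^2}\,e^{\Delta/2}\Big(\frac{x+x'-y-y'}2\Big)\,d(x-x',y-y'),
$$
up to $O(e^{-cL^2})$ from paths that visit two copies of the support. The bound (A.1) is integrable against polynomial weights on $\mathbb R^6$, and also on the diagonals $y=\pm x$. This proves the statements about thermal size.

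The free covariance $(1-p)^{-1}$ is the identity plus a uniformly bounded kernel. By (A.1), (A.2) and dominated convergence, we may replace $L(p\otimes p-e^{-H_2})$ by
$$
g\int_0^1(p^t\otimes p^t)\,\delta(x-x')\,(p^{1-t}\otimes p^{1-t})\,dt .
$$
The resulting error is $o(1)$ in $LU(1)/|\Lambda|$, in $L\operatorname{Tr}\Pi/|\Lambda|$, and in the kernel of $L\Pi$ measured in $L^1((1+|x|^2)dx)$.

For the replacement, $2LU(1)/|\Lambda|=ge^{-2/L^2}$. Its direct and exchange contractions are equal, and each is
$$
g\int_0^1p^t\,\Big[\frac p{1-p}(x,x)\Big]\,p^{1-t}\,dt=g\,\frac{N_{\rm free}}{|\Lambda|}\,p .
$$
Since $N_{\rm free}/|\Lambda|\to\rho_c$, we get $L\alpha_1\to2g\rho_c$. It follows that $L\Pi'$ tends to zero in the weighted $L^1$ norm and in trace per unit volume. The bound on $\widehat\Pi'$ follows because its kernel is even and has integral zero. $\square$

## References

- [AMT01] P. Arnold, G. Moore, B. Tomášik, *$T_c$ for homogeneous dilute Bose gases: a second-order result*, arXiv:cond-mat/0107124.
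- [BFKT10] T. Balaban, J. Feldman, H. Knörrer, E. Trubowitz, *The temporal ultraviolet limit for complex bosonic many-body models*, Ann. Henri Poincaré 11 (2010).
- [BG20] N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020).
- [BBD24] R. Bauerschmidt, T. Bodineau, B. Dagallier, *Stochastic dynamics and the Polchinski equation: an introduction*, arXiv:2307.07619.
- [BBHLV99] G. Baym, J.-P. Blaizot, M. Holzmann, F. Laloë, D. Vautherin, *The transition temperature of the dilute interacting Bose gas*, Phys. Rev. Lett. 83 (1999).
- [BCG+80] G. Benfatto, M. Cassandro, G. Gallavotti, F. Nicolò, E. Olivieri, E. Presutti, E. Scacciatelli, *Ultraviolet stability in Euclidean scalar field theories*, Comm. Math. Phys. 71 (1980).
- [BL76] H. J. Brascamp, E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).
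- [Duc21] P. Duch, *Flow equation approach to singular stochastic PDEs*, arXiv:2109.11380.
- [EX20] D. Erhard, W. Xu, *Weak universality of $\Phi^4_3$: polynomial potential and general smoothing mechanism*, arXiv:2005.05453.
- [Fel74] J. Feldman, *The $\lambda\varphi^4_3$ field theory in a finite volume*, Comm. Math. Phys. 37 (1974).
- [FKSS22] J. Fröhlich, A. Knowles, B. Schlein, V. Sohinger, *The mean-field limit of quantum Bose gases at positive temperature*, J. Amer. Math. Soc. 35 (2022).
- [FKSS23] J. Fröhlich, A. Knowles, B. Schlein, V. Sohinger, *The Euclidean $\phi^4_2$ theory as a limit of an interacting Bose gas*, arXiv:2201.07632.
- [Gin71] J. Ginibre, *Some applications of functional integration in statistical mechanics*, in Statistical Mechanics and Quantum Field Theory, Gordon and Breach, 1971.
- [GJ73] J. Glimm, A. Jaffe, *Positivity of the $\phi^4_3$ Hamiltonian*, Fortschr. Phys. 21 (1973).
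- [GM24] M. Gubinelli, S.-J. Meyer, *The FBSDE approach to sine-Gordon up to $6\pi$*, arXiv:2401.13648.
- [HX18] M. Hairer, W. Xu, *Large-scale behavior of three-dimensional continuous phase coexistence models*, Comm. Pure Appl. Math. 71 (2018).
- [Jan98] S. Janson, *New versions of Suen's correlation inequality*, Random Structures Algorithms 13 (1998).
- [JR26] L. Jougla, N. Rougerie, *$\Phi^4_2$ theory limit of a many-body bosonic free energy*, arXiv:2512.10704.
- [LNR15] M. Lewin, P. T. Nam, N. Rougerie, *Derivation of nonlinear Gibbs measures from many-body quantum mechanics*, J. Éc. polytech. Math. 2 (2015).
- [LNR21] M. Lewin, P. T. Nam, N. Rougerie, *Classical field theory limit of many-body quantum Gibbs states in 2D and 3D*, Invent. Math. 224 (2021).
- [Lia26] H. Liang, *An upper-symbol approach to $\Phi^4_d$ limits of Bose gases*, arXiv:2609.26518.
- [LSSY05] E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, *The Mathematics of the Bose Gas and its Condensation*, Birkhäuser, 2005.
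- [MW20] A. Moinat, H. Weber, *Space-time localisation for the dynamic $\Phi^4_3$ model*, Comm. Pure Appl. Math. 73 (2020).
- [MBH01] E. Mueller, G. Baym, M. Holzmann, *Finite size scaling and the role of the thermodynamic ensemble in the transition temperature of a dilute Bose gas*, arXiv:cond-mat/0105359.
- [NNSS26] P. T. Nam, T. T. Nguyen, I. Stuhl, Y. Suhov, *A refined upper bound on the critical temperature for dilute Bose gases*, arXiv:2611.21916.
- [NZZ25] P. T. Nam, R. Zhu, X. Zhu, *$\Phi^4_3$ theory from many-body quantum Gibbs states*, arXiv:2502.04884.
- [Pen67] O. Penrose, *Convergence of fugacity expansions for classical systems*, in Statistical Mechanics: Foundations and Applications, Benjamin, 1967.
- [Pol84] J. Polchinski, *Renormalization and effective Lagrangians*, Nucl. Phys. B 231 (1984).
- [SU09] R. Seiringer, D. Ueltschi, *Rigorous upper bound on the critical temperature of dilute Bose gases*, Phys. Rev. B 80 (2009).
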